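\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\AR}{\mathcal{AR}}
\newcommand{\dz}[1]{\|#1\|_{\T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Long-range operators at every phase]{The spectral type of quasi-periodic long-range operators at every phase}
\author{Claude}
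\date{Autonomous unpublished manuscript}

\begin{abstract}
Ge and You proved Anderson localization for long-range operators on $\Z^d$ with cosine potential, at Diophantine frequencies and phases, when the dual cocycle is almost reducible on the whole spectrum. We treat \emph{every phase} and every analytic hopping, on whatever part of the spectrum is almost reducible. Phases with finitely many resonances are localized. At all other phases the spectrum is simple, and its measure class is given by a Markov chain that is explicit in the integrated density of states. This yields necessary and sufficient conditions for an energy to be an eigenvalue, for pure point spectrum, and for localization. We also show that reducibility at all candidate eigenvalues does not imply localization.
\end{abstract}

\maketitle

\section{Introduction}
We study the following operators on $\ell^2(\Z^d)$:
\begin{equation}\label{L}
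(L_\theta u)_n=\sum_{k\in\Z^d}\hat V_ku_{n-k}+2\cos2\pi(\theta+n\cdot\alpha)u_n .
\end{equation}
Here $\hat V_k$ are the Fourier coefficients of $V\in C^\omega(\T^d,\R)$, and $\theta\in\T$ is the phase. Throughout, the frequency $\alpha$ is fixed and Diophantine: $\dz{k\cdot\alpha}\ge\kappa|k|^{-\tau}$ for $k\ne0$, where $\dz{\cdot}$ is the distance to $\Z$ and $|k|=\sum|k_i|$. The Aubry dual of \eqref{L} is
\begin{equation}\label{H}
(H_xu)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n,\qquad n\in\Z .
\end{equation}
The two families have the same spectrum $\Sigma$. We write $\AR$ for the set of $E\in\Sigma$ at which the cocycle of \eqref{H} is almost reducible. For $V=2\lambda\sum_i\cos2\pi x_i$, \eqref{L} is a multiple of a Schr\"odinger operator on $\Z^d$, which for $d=1$ is the almost Mathieu operator (AMO).

We say that $L_\theta$ has \emph{Anderson localization} (AL) in $I\subset\R$ if $\Ran\chi_I(L_\theta)$ is spanned by exponentially decaying eigenfunctions. Let $\Theta$ be the set of Diophantine phases, those for which $\dz{2\theta+k\cdot\alpha}\ge\gamma(1+|k|)^{-\tau'}$ for some $\gamma,\tau'>0$ and all $k$. For $d=1$, AL at all $\theta\in\Theta$ is due to Jitomirskaya \cite{J} for the supercritical AMO and to Bourgain and Jitomirskaya \cite{BJ} for small $V$. Reducibility of the dual cocycle was used in \cite{AYZ,JK,GYZ1} to treat almost every phase. Ge and You \cite[Theorem 1.1]{GY} then proved, in every dimension, that AL holds for all $\theta\in\Theta$ provided $\Sigma=\AR$. See \cite{CSZ} for a multi-scale approach and \cite{CLSW} for power-law hopping.

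Outside $\Theta$ localization can fail \cite{JS}. The usual measure of phase resonance is
$$
\delta(\theta)=\limsup_{|k|\to\infty}\frac{-\ln\dz{2\theta+k\cdot\alpha}}{|k|}.
$$
For the AMO, Jitomirskaya and Liu \cite{JL1} found a transition from AL to singular continuous spectrum where $\delta$ equals the Lyapunov exponent. They have recently located the transition for all frequencies \cite{JL2}. These theorems do not cover the transition line itself. For general $V$ and $d$, the closest result to ours is that of Ge, You and Zhou \cite{GYZ2}: if $V_0$ is analytic in a strip of width $h$ and $\delta(\theta)<2\pi h$, then AL holds for $V=\lambda V_0$ with $\lambda$ small, depending on $\delta(\theta)$. This is a sufficient condition. It does not say which phases are localized for a given $V$, nor what happens at the others. We answer both questions on $\AR$.

We need some notation. Let $\rho:\R\to[0,\frac12]$ be the rotation number, so that $1-2\rho$ is the integrated density of states. For $\ell\in\Z^d\setminus\{0\}$ let
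$$
G_\ell=\{E:\ 2\rho(E)=\ell\cdot\alpha \bmod 1\}
$$
be the closure of the gap with label $\ell$, possibly a single point. Let $|G_\ell|$ be its length and $c_\ell$ its midpoint. Call $\theta$ \emph{completely resonant} if $2\theta\in\Z^d\cdot\alpha+\Z$. For any other $\theta$ there is a unique energy $E(\theta)$ with $\rho(E(\theta))=\dz\theta$, and we put
$$E_m=E_m(\theta)=E(\theta+m\cdot\alpha),\qquad m\in\Z^d.$$
As in \cite{AJ}, $k\ne0$ is called an \emph{$\e$-resonance} of $\theta$ if $\dz{2\theta+k\cdot\alpha}<e^{-\e|k|}$.

Given $k\neq0$, define $t\in(-\frac14,\frac14]$ by $2t=2\theta+k\cdot\alpha\bmod1$. For $|m|\le|k|/10$ let $g(k,m)$ be the length of the gap on which $\rho=\dz{\theta-t+m\cdot\alpha}$. For small $t$, this is the gap of label $\pm(k-2m)$ that lies between $E_m$ and $E_{k-m}$. Set
\begin{equation}\label{p}
p(k,m)=\frac12-\frac12\sqrt{\Big(1-\frac{g(k,m)^2}{|E_m-E_{k-m}|^2}\Big)_+}\,,
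\end{equation}
and set $p(k,m)=0$ for $|m|>|k|/10$.

\begin{Definition}[Reflection chain]
Suppose $\theta$ has infinitely many $\e$-resonances, so that it is not completely resonant. List them as $k_1,k_2,\dots$ with $|k_j|$ nondecreasing. Let $X_0$ have any distribution that charges every point of $\Z^d$, and define a Markov chain by
$$
X_j=\begin{cases}k_j-X_{j-1}&\text{with probability }p(k_j,X_{j-1})\quad(\text{a \emph{jump}}),\\ X_{j-1}&\text{otherwise.}\end{cases}
$$
We denote by $\nu_\theta$ the law of $E_\infty=\lim_jE_{X_j}$. The limit exists by Lemma \ref{chain}.
\end{Definition}

In the next three statements, $V$ is any real analytic function and $I\subset\R$ is an open set that meets $\Sigma$ and satisfies $\bar I\cap\Sigma\subset\AR$. Such sets cover $\AR$. Under the hypothesis of \cite{GY} one may take $I=\R$.

\begin{Theorem}\label{main}
For all sufficiently small $\e>0$ and every $\theta\in\T$ the following holds.
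\begin{enumerate}
\item If $\theta$ has finitely many $\e$-resonances, then $L_\theta$ has AL in $I$.
\item Otherwise, the restriction of $L_\theta$ to $\Ran\chi_I(L_\theta)$ is unitarily equivalent to multiplication by $E$ on $L^2(I,\nu_\theta)$. The measure $\nu_\theta|_I$ is carried by a set of Hausdorff dimension zero. Its point part comes from the paths with finitely many jumps, and its continuous part from the paths with infinitely many jumps.
\end{enumerate}
In case \textup{(2)}, $L_\theta$ therefore has pure point spectrum in $I$ if and only if almost every path with $E_\infty\in I$ makes finitely many jumps.
\end{Theorem}

The eigenvalues can be described without the chain.

\begin{Theorem}\label{eig}
Let $\theta\in\T$ and $E\in I\cap\Sigma$. Then $E$ is an eigenvalue of $L_\theta$ if and only if $\rho(E)=\dz{\theta+m\cdot\alpha}$ for some $m\in\Z^d$ and
\begin{equation}\label{series}
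\sum_{\ell:\,|G_\ell|>0}\frac{|G_\ell|^2}{|E-c_\ell|^2}<\infty .
\end{equation}
In that case, its eigenfunctions decay exponentially if and only if there is $c>0$ such that
\begin{equation}\label{expcond}
|G_\ell|\le e^{-c|\ell|}\dz{2\rho(E)-\ell\cdot\alpha}
\end{equation}
for all but finitely many of the gaps that meet $I$.
\end{Theorem}

Together, the two theorems give a necessary and sufficient condition for AL at every phase. To compare them with earlier work, let $\gamma_-$ and $\gamma_+$ be the lower and upper limits of $-|\ell|^{-1}\ln|G_\ell|$ as $|\ell|\to\infty$ along the gaps that meet $I$.

\begin{Corollary}\label{cor}
If $\delta(\theta)<\gamma_-$, then $L_\theta$ has AL in $I$. If $\delta(\theta)>\gamma_+$, then $L_\theta$ has purely singular continuous spectrum in $I$. One always has $\gamma_->0$, and $\gamma_-\ge2\pi h$ if almost reducibility holds in the strip of width $h$ on $\bar I\cap\Sigma$.
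\end{Corollary}

\begin{Remark}
Corollary \ref{cor} contains \cite[Theorem 1.1]{GY} and the result of \cite{GYZ2} quoted above. The bound $\gamma_-\ge2\pi h$ is essentially the gap estimate of \cite{LYZZ}. For the AMO, $\gamma_-$ and $\gamma_+$ both equal the Lyapunov exponent \cite{GYZ2}. We thus recover the transition of \cite{JL1}, while Theorems \ref{main} and \ref{eig} also apply on the transition line. Our criteria take the integrated density of states as input. We do not compute $\gamma_\pm$ for the Laplacian in dimension $d\ge2$.
\end{Remark}

One might hope for a simpler answer. The AMO suggests that eigenvalues disappear once $\delta(\theta)$ is large. The arithmetic Aubry duality of \cite{GY} suggests that $L_\theta$ has AL whenever the cocycle is reducible at every $E_m(\theta)$. Both statements fail in general, and the chain cannot be omitted from Theorem \ref{main}.

\begin{Theorem}\label{example}
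Let $V_0$ be a real trigonometric polynomial and let $\lambda$ be small. Arbitrarily close to $\lambda V_0$ on the strip of width $1$ there is an analytic $V$ with $\Sigma=\AR$, and there is a phase $\theta$ with $\delta(\theta)=\infty$, such that
\begin{enumerate}
\item every $E_m(\theta)$ is an eigenvalue of $L_\theta$ with an exponentially decaying eigenfunction, and the cocycle is analytically reducible at every $E_m(\theta)$;
\item the singular continuous spectrum of $L_\theta$ equals $\Sigma$.
\end{enumerate}
\end{Theorem}

We now describe the method. Like Ge and You, we approximate $\theta$ by localized phases. Their argument needs the eigenfunctions with distant labels to carry uniformly little weight at a fixed site. At strongly resonant phases this fails, and we follow the weight instead. At a resonance $k$, the reflection $n\mapsto k-n$ composed with complex conjugation is almost a symmetry of $L_\theta$. Up to exponentially small errors, the resonance rotates the eigenfunctions labelled $m$ and $k-m$ into each other. We show that the squared sine of the angle is \eqref{p}, however small the gap and the detuning may be. Different histories of reflections end at different labels. Hence there is no interference, and the squared amplitudes evolve as a Markov chain.

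The picture of pairwise resonances goes back to \cite{Sinai,FSW}, and the role of reflections to \cite{JS,JL1}. The reducibility input, Proposition \ref{kam}, is a variant of the structured almost reducibility of \cite{GYZ1,GYZ2}. We prove the form we need in the Appendix.

\section{Preliminaries}
The letters $C,c$ denote positive constants that may change from line to line. Inner products are antilinear in the first slot. Identifying $\R^2$ with $\C$, we write a real $2\times2$ matrix $A$ as $z\mapsto A^+z+A^-\bar z$, so that $\|A\|=|A^+|+|A^-|$. For a function with Fourier modes in $\frac12\Z^d$ put $\|f\|_h=\sum_k|\hat f(k)|e^{2\pi h|k|}$. For a matrix function put $\|F\|_h=\|F^+\|_h+\|F^-\|_h$. These norms are submultiplicative. Up to an arbitrarily small loss of width, they are equivalent to supremum norms on strips.

Let $R_\xi$ be the rotation by $2\pi\xi$, and let $Q_n(x)=R_{n\cdot x/2}$. Then $\|Q_n\|_h=e^{\pi h|n|}$, and the map $F\mapsto Q_{-n}FQ_n$ fixes $F^+$ and multiplies $F^-$ by $e^{-2\pi in\cdot x}$. Every elliptic $A\in SL(2,\R)$ can be written as $PR_\xi P^{-1}$, where
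\begin{equation}\label{P}
P^+=\cosh r,\qquad |P^-|=\sinh r,\qquad r\ge0 .
\end{equation}
A direct computation gives
\begin{equation}\label{Pest}
|A^-|=|\sin2\pi\xi|\sinh2r,\qquad \|P-\Id\|\le\sinh2r,\qquad\|P\|^2\le1+2\sinh2r .
\end{equation}

\subsection{Quasi-periodic cocycles}
A continuous map $A:\T^d\to SL(2,\R)$ defines the cocycle $(x,w)\mapsto(x+\alpha,A(x)w)$. If $A$ is homotopic to a constant, the cocycle has a rotation number $\rho(A)\in\T$. A conjugacy of degree $\ell$ is a map $\Phi=\Phi_0Q_\ell$, where $\Phi_0:\T^d\to SL(2,\R)$ is homotopic to a constant. These are the lifts of the maps $\T^d\to PSL(2,\R)$. Such a $\Phi$ transforms $A$ into $\Phi(\cdot+\alpha)^{-1}A\Phi$ and subtracts $\ell\cdot\alpha/2$ from the rotation number. For constant $A$ we have the standard bound
\begin{equation}\label{holder}
\dz{\rho(A+F)-\rho(A)}\le C(\|A\|)\,\|F\|_0^{1/2}.
\end{equation}
Indeed, for small $F$ the circle maps of $A+F(x)$ lie between those of the constants $R_{\pm C\|F\|_0}A$.

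The cocycle of \eqref{H} is $S^V_E=\left(\begin{smallmatrix}E-V&-1\\1&0\end{smallmatrix}\right)$, and $\rho(E)=\rho(S_E^V)$. A cocycle, or the corresponding energy, is \emph{$h$-almost reducible} if a sequence of its conjugates, by conjugacies of finite $\|\cdot\|_h$ norm, converges in $\|\cdot\|_h$ to a constant. The set $\AR$ consists of the $E\in\Sigma$ that are $h$-almost reducible for some $h>0$.

\begin{Proposition}\label{kam}
Let $E_*\in\Sigma$ be $h$-almost reducible, let $h/2\le h'<h$, and put $\sigma=\min\{h,1\}/10$. There is $C$ such that the following holds whenever $|E-E_*|+\|V'-V\|_h$ is small enough. The cocycle $S^{V'}_E$ is $h'$-almost reducible. If its rotation number $\rho$ lies in $\Theta$, then it is conjugated to $R_\rho$ by a map
$$B=\tilde B\,Q_{-\ell}PQ_\ell ,$$
where $\tilde B:\T^d\to SL(2,\R)$, $\ell\in\Z^d$, $P$ is a constant of the form \eqref{P}, and
$$
\eta:=\dz{2\rho+\ell\cdot\alpha}\le e^{-\sigma|\ell|},\qquad\|\tilde B\|_\sigma\le Ce^{\sqrt{|\ell|}},\qquad\sinh2r\le Ce^{-2\pi h'|\ell|}/\eta .
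$$
\end{Proposition}

In particular $\AR$ is relatively open in $\Sigma$, and the width $h$ can be chosen uniformly on compact subsets of $\AR$.

\subsection{The integrated density of states}
We use the following standard facts; see \cite{JM,DS,Puig}. The function $\rho(E)$ is continuous and nonincreasing. It is locally constant exactly off $\Sigma$, which is also where $S_E^V$ is uniformly hyperbolic, and there $2\rho\in\Z^d\cdot\alpha+\Z$. The function $\mathcal N=1-2\rho$ is the integrated density of states of both \eqref{H} and \eqref{L}:
\begin{equation}\label{ids}
d\mathcal N(B)=\int_\T\la\delta_n,\chi_B(L_\theta)\delta_n\ra\,d\theta .
\end{equation}
On its domain, $E(\phi)$ is therefore continuous, even, and decreasing in $(0,\frac12)$. Its direction of monotonicity is $\varsigma(\phi)=-\sgn\sin2\pi\phi$. Since $\mathcal N$ is monotone in $V$, both $E(\phi)$ and the endpoints of $G_\ell$ are $1$-Lipschitz functions of $V$ in the supremum norm.

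\subsection{Aubry duality}\label{dual}
Let $f:\T^d\to\C$ be analytic and put $U=(f,e^{-2\pi i\theta}f(\cdot-\alpha))^T$. Then $L_\theta\hat f=E\hat f$ if and only if $S_E^VU=e^{2\pi i\theta}U(\cdot+\alpha)$.

Suppose this holds with $f\ne0$ and $\theta$ not completely resonant. Then $S^V_E$ is analytically reducible, by the following well-known argument (cf.\ \cite{Puig}). The vector $U$ vanishes nowhere and $\det(U,\bar U)$ is constant. If the constant were zero, then $U=\chi\bar U$ with $\chi$ continuous, unimodular and $\chi(\cdot+\alpha)=e^{-4\pi i\theta}\chi$, so $\theta$ would be completely resonant. Hence a multiple of $(\operatorname{Re}U,\pm\operatorname{Im}U)$ conjugates $S^V_E$ to a constant rotation.

We write $L'_\theta=\partial_\theta L_\theta$. This is multiplication by $-4\pi\sin2\pi(\theta+n\cdot\alpha)$, and it does not depend on $V$.

\section{Eigenfunctions via reducibility}\label{sec3}
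Fix $h$ such that every energy in $\bar I\cap\Sigma$ is $h$-almost reducible, and fix $h'$ and $\sigma$ as in Proposition \ref{kam}. Let $I_s$ be the open $sa$-neighborhood of $I$. By compactness we can fix $a>0$ so that the conclusion of the proposition holds, with one constant $C$, for all $E\in I_3\cap\Sigma$. We shall prove Theorem \ref{main} for any fixed $0<\e\le\sigma/8$.

Sections \ref{sec3}--\ref{sec5} use Proposition \ref{kam} only through the next lemma. Two-center bounds such as \eqref{two} come from \cite{GYZ1}.

\begin{Lemma}\label{bloch}
Let $\phi\in\Theta$ and $E=E(\phi)\in I_3$. There are a normalized solution of $L_\phi u_\phi=Eu_\phi$ and a vector $\ell\in\Z^d$ with $\eta:=\dz{2\phi+\ell\cdot\alpha}\le e^{-\sigma|\ell|}$ such that, with $\Lambda=Ce^{2\sqrt{|\ell|}}$,
\begin{gather}
|u_\phi(n)|\le\Lambda\big(e^{-\sigma|n|}+\min\{1,e^{-2\pi h'|\ell|}/\eta\}\,e^{-\sigma|n-\ell|}\big),\label{two}\\
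\varsigma(\phi)\la u_\phi,L'_\phi u_\phi\ra\ge\eta/\Lambda,\label{slope}\\
|\rho(E')-\rho(E)|\le\Lambda|E'-E|^{1/2}\quad\text{for all }E'\in\R.\label{hol}
\end{gather}
\end{Lemma}

\begin{proof}
The map $u\mapsto\overline{u(-\cdot)}$ intertwines $L_\phi$ and $L_{-\phi}$, so we may assume $\phi=\rho(E)$. Let $v=(1,-i)^T/\sqrt2$, so that $R_\xi v=e^{2\pi i\xi}v$. With $B$ from Proposition \ref{kam}, put
$$
U=Bv=\cosh r\,\tilde Bv+b\sinh r\,e^{2\pi i\ell\cdot x}\tilde B\bar v,\qquad|b|=1 .
$$
Then $S^V_EU=e^{2\pi i\phi}U(\cdot+\alpha)$. So $U=(f,e^{-2\pi i\phi}f(\cdot-\alpha))^T$, and $u_\phi=\hat f/\|f\|_{L^2}$ is an eigenfunction. The number $2\|f\|_{L^2}^2=\|U\|_{L^2}^2$ lies between $\|\tilde B\|_0^{-2}\cosh2r$ and $\|\tilde B\|_0^2\cosh2r$. This gives \eqref{two}.

Integrating $\det(U,\bar U)=\det(v,\bar v)=i$ yields $\sum_n|\hat f(n)|^2\sin2\pi(\phi+n\cdot\alpha)=\frac12$. Hence $\la u_\phi,L_\phi'u_\phi\ra=-2\pi/\|f\|_{L^2}^2$, which gives \eqref{slope}.

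Finally, $\tilde BQ_{-\ell}$ conjugates $S^V_E$ to $A=PR_{\phi+\ell\cdot\alpha/2}P^{-1}$, and $\|A\|\le C$ by \eqref{Pest}. It conjugates $S^V_{E'}$ to $A+O(\|\tilde B\|_0^2|E'-E|)$, so \eqref{hol} follows from \eqref{holder}.
\end{proof}

For $\theta\in\Theta$ and $E_m(\theta)\in I_3$, the vector $\psi_m^\theta=u_{\theta+m\cdot\alpha}(\cdot-m)$ is an eigenfunction of $L_\theta$ with eigenvalue $E_m(\theta)$. These eigenvalues are distinct, because
\begin{equation}\label{diff}
\big|\dz x-\dz y\big|=\min\{\dz{x-y},\dz{x+y}\}.
\end{equation}

Let $\mathcal D(K)$ be the set of $\theta\in\Theta$ that have no $\frac\sigma4$-resonance with $|k|>K$. Take $\theta\in\mathcal D(K)$, and let $\ell$ be the vector that Lemma \ref{bloch} attaches to $\theta+m\cdot\alpha$. Then $k=2m+\ell$ satisfies $\dz{2\theta+k\cdot\alpha}\le e^{-\sigma|\ell|}$. So either $|k|\le K$, or $|\ell|\le|k|/4$ and hence $|\ell|\le2|m|/3$. In both cases
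$$|\ell|\le K+2|m|,\qquad |m|/3-K\le|m+\ell|\le K+2|m| .$$
It follows that
\begin{gather}
|\psi_m^\theta(n)|\le Ce^{C\sqrt{K+|m|}}\exp\big(-\sigma\max\{0,\ |m|/3-K-|n|,\ |n|-K-2|m|\}\big),\label{tail}\\
|\rho(E)-\rho(E_m)|\le Ce^{C\sqrt{K+|m|}}|E-E_m|^{1/2}\quad\text{for all }E\in\R.\label{sep}
\end{gather}
These bounds do not depend on the strength of the resonances with $|k|\le K$.

\begin{Lemma}\label{approx}
Let $\beta>0$ and $K'>K\ge K_0(\beta)$. Suppose $\theta$ has no $\beta$-resonance with $K<|k|<K'$. Then each of the two intervals of length $\frac14e^{-\beta K'}$ adjacent to $\theta$ contains a positive measure set of phases that have no $2\beta$-resonance with $|k|>K$.
\end{Lemma}

\begin{proof}
For $\theta'$ in these intervals and $K<|k|<K'$ we have $\dz{2\theta'+k\cdot\alpha}\ge\frac12e^{-\beta|k|}\ge e^{-2\beta|k|}$. The remaining $k$ exclude a set of measure at most $\sum_{|k|\ge K'}2e^{-2\beta|k|}<\frac14e^{-\beta K'}$.
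\end{proof}

For completely resonant $\theta$ we define $E_m(\theta)=\lim_{\theta'\downarrow\theta}E_m(\theta')$.

\begin{Proposition}\label{finite}
Let $K$ be large, and suppose $\theta\in\T$ has no $\frac\sigma8$-resonance with $|k|>K$. Then $\Ran\chi_{I_3}(L_\theta)$ has an orthonormal basis $\{\psi^\theta_m:E_m(\theta)\in I_3\}$ with $L_\theta\psi^\theta_m=E_m(\theta)\psi^\theta_m$, and \eqref{tail} and \eqref{sep} hold.
\end{Proposition}

\begin{proof}
We first recall the argument of \cite{JK} for almost every phase. By covariance,
$$
\int_\T\sum_{m:E_m(\theta)\in I_3}\la\delta_n,\chi_{\{E_m(\theta)\}}(L_\theta)\delta_n\ra\,d\theta=\int_{E(\phi)\in I_3}\dim\ker(L_\phi-E(\phi))\,d\phi\ \ge\ d\mathcal N(I_3).
$$
By \eqref{ids} the left side is at most $d\mathcal N(I_3)$. So equality holds, and the $\psi_m^\theta$ span $\Ran\chi_{I_3}(L_\theta)$ for almost every $\theta$.

For the given $\theta$, Lemma \ref{approx} provides such phases $\theta_i\in\mathcal D(K)$ with $\theta_i\downarrow\theta$. By \eqref{tail} we may pass to a subsequence along which $\psi_m^{\theta_i}$ converges in $\ell^2$ whenever $E_m(\theta)\in I_3$. The limits $\psi^\theta_m$ are orthonormal eigenfunctions, and \eqref{tail} and \eqref{sep} persist. For $F\in C_c(I_3)$,
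$$\la\delta_n,F(L_{\theta_i})\delta_n\ra=\sum_mF(E_m(\theta_i))|\psi_m^{\theta_i}(n)|^2 .$$
By \eqref{tail} and dominated convergence the same identity holds at $\theta$. This is completeness.
\end{proof}

Proposition \ref{finite} proves Theorem \ref{main}(1). It applies to every $\theta\in\Theta$. There the eigenvalues in $I_3$ are simple, so the two definitions of $\psi_m^\theta$ agree up to a unimodular factor. From now on we adjust such factors freely.

\section{The rotation at a resonance}\label{sec4}
In this section $K=|k|$ is large, $2\theta^0+k\cdot\alpha\in\Z$, $|m|\le K/10$ and $\phi=\theta^0+m\cdot\alpha$. Note that $\dz{2\phi}\ge cK^{-\tau}$ and
$$E_m(\theta^0+t)=E(\phi+t),\qquad E_{k-m}(\theta^0+t)=E(\phi-t).$$
Let $G=\rho^{-1}(\dz\phi)$, with length $g$ and midpoint $\bar E$, and let $\varsigma=\varsigma(\phi)$. The \emph{window} is the interval
$$\mathcal W=\{E:\ |\rho(E)-\dz\phi|\le2e^{-\e K}\}.$$
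We write $x\approx y$ if $\|x-y\|\le e^{-cK}$. We call $t$ \emph{admissible} if $|t|\le2e^{-\e K}$ and $\theta^0+t\in\mathcal D(K)$. We call it \emph{mild} if in addition $|t|\ge e^{-\sigma K/2}$.

\begin{Lemma}\label{window}
\textup{(i)} The length of $\mathcal W$ tends to $0$ as $K\to\infty$, uniformly in $\theta^0$ and $m$.

\textup{(ii)} Let $0<|t_1|\le e^{-\e K}$. On each side of $t_1$, within distance $t_1^2$, there is a positive measure set of $t$ for which $\theta^0+t$ lies in $\Theta$ and has no $\e$-resonance of length greater than $K$. Such $t$ are admissible.
\end{Lemma}

\begin{proof}
(i) Otherwise some fixed open interval lies in windows with arbitrarily large $K$. Then $\rho$ is constant on it, with $2\rho=\ell\cdot\alpha\bmod 1$ for a fixed $\ell$. So $\dz{(\ell\pm(k-2m))\cdot\alpha}\le4e^{-\e K}$ for one choice of sign, which contradicts the Diophantine condition.

(ii) For $K<|k'|<K':=c|t_1|^{-1/\tau}$ we have
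$$\dz{2(\theta^0+t_1)+k'\cdot\alpha}\ge\kappa(2|k'|)^{-\tau}-2|t_1|\ge e^{-\e|k'|/2}.$$
Apply Lemma \ref{approx} with $\beta=\e/2$.
\end{proof}

The antiunitary involution $(Ju)(n)=\overline{u(k-n)}$ satisfies $JL_{\theta^0+t}J=L_{\theta^0-t}$. Let
$$\Pi=\chi_G(L_{\theta^0}),\qquad\mathcal H=\Ran\Pi,\qquad M=(L_{\theta^0}-\bar E)|_{\mathcal H},\qquad D=\Pi L'_{\theta^0}|_{\mathcal H}.$$
Then $J\mathcal H=\mathcal H$, $JMJ=M$ and $JDJ=-D$.

\begin{Proposition}\label{rot}
Suppose $\mathcal W$ meets $I_1$ and $K$ is large. Then $\mathcal H$ has an orthonormal basis $\mathbf e,J\mathbf e$ in which
\begin{equation}\label{MD}
M=\begin{pmatrix}0&\bar\zeta\\ \zeta&0\end{pmatrix},\qquad D=\varsigma\begin{pmatrix}s&0\\0&-s\end{pmatrix},\qquad|\zeta|=\frac g2,\quad K^{-C}\le s\le4\pi .
\end{equation}
For $t\ne0$ put $\omega(t)=(g^2/4+s^2t^2)^{1/2}$, and define $\vartheta=\vartheta(t)\in[0,\frac\pi4)$ by $\tan2\vartheta=g/(2s|t|)$. Then:
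\begin{enumerate}
\item[(a)] If $t$ is mild, then $\psi_m^{\theta^0+t}\approx\mathbf e$ and $|\psi_m^{\theta^0+t}(n)|\le K^Ce^{-\sigma|n-m|}$.
\item[(b)] If $t$ is admissible, then for some $b$ with $|b|=1$,
$$\psi_m^{\theta^0+t}\approx\cos\vartheta\,\mathbf e+b\sin\vartheta\,J\mathbf e,\qquad\psi_{k-m}^{\theta^0+t}\approx-\bar b\sin\vartheta\,\mathbf e+\cos\vartheta\,J\mathbf e .$$
\item[(c)] If $0<|t|\le e^{-\e K}$ and $\rho(E)=\dz{\phi+t}$, then $|E-\bar E|/\omega(t)\approx1$.
\item[(d)] For each fixed $h''\in[h/4,h')$ we have $g\le e^{-2\pi h''|k-2m|}$ once $K$ is large.
\end{enumerate}
\end{Proposition}

\begin{proof}
By Lemma \ref{window}, $\mathcal W\subset I_2$ and mild values of $t$ exist. Proposition \ref{finite} applies to $\theta^0$ with the present $K$. By \eqref{diff}, $E_n(\theta^0)\in G$ only for $n=m$ and $n=k-m$, and these two eigenvalues are the two endpoints of $G$. So $\dim\mathcal H=2$, and $M$ has eigenvalues $\pm g/2$.

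\smallskip
\emph{Step 1. Let $u$ be a unit vector with $\|u\|_{\ell^2(|n|>4K)}\approx0$ and $(L_{\theta^0}-E)u\approx0$ for some $E\in\mathcal W$. Then $u\approx\Pi u$.}

We have $\chi_{\R\setminus I_3}(L_{\theta^0})u\approx0$, because $E\in I_2$. Expand the rest of $u$ in the basis $\psi_n^{\theta^0}$. By \eqref{tail}, the terms with $|n|>30K$ contribute $\approx0$. For $|n|\le30K$ and $n\ne m,k-m$, \eqref{diff} gives $|\rho(E)-\rho(E_n(\theta^0))|\ge cK^{-\tau}$. Then $|E-E_n(\theta^0)|\ge e^{-C\sqrt K}$ by \eqref{sep}, so these terms also contribute $\approx0$.

By \eqref{tail}, Step 1 applies to $\psi_m^{\theta^0+t}$ and $\psi_{k-m}^{\theta^0+t}$ for every admissible $t$.

\smallskip
\emph{Step 2. Proof of \eqref{MD} and \textup{(a)}.}
Let $t$ be admissible, let $\psi=\psi_m^{\theta^0+t}$, and let $\ell,\eta$ be attached to $\phi+t$ by Lemma \ref{bloch}. We have $|\ell|\le2K$ and $\eta=\dz{(\ell-k+2m)\cdot\alpha+2t}\le e^{-\sigma|\ell|}$. Hence
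\begin{equation}\label{alt}
\text{either}\quad\ell=k-2m,\ \ \eta=2|t|\le e^{-4\sigma K/5},\qquad\text{or}\quad\eta\ge cK^{-\tau},\ \ |\ell|\le C\ln K .
\end{equation}
If $t$ is mild, the second case holds, and \eqref{two} and \eqref{slope} give
\begin{equation}\label{onecenter}
|\psi(n)|\le K^Ce^{-\sigma|n-m|},\qquad s':=\varsigma\la\psi,L'_{\theta^0}\psi\ra\ge K^{-C}.
\end{equation}
The vector $J\psi$ is concentrated at $k-m$, so $\la J\psi,\psi\ra\approx0$ and $\la J\psi,L'_{\theta^0}\psi\ra\approx0$. By Step 1, the pair $\psi,J\psi$ is exponentially close to an orthonormal basis of $\mathcal H$, and in that basis $D\approx\varsigma\operatorname{diag}(s',-s')$. So $D$ has a unit eigenvector $\mathbf e\approx\psi$ with eigenvalue $\varsigma s$, where $s\approx s'$.

Since $JDJ=-D$, the vector $J\mathbf e$ is an eigenvector for $-\varsigma s$. In particular $s$ and the line through $\mathbf e$ do not depend on $t$. Since $JMJ=M$, the two diagonal entries of $M$ in the basis $\mathbf e,J\mathbf e$ are equal. They vanish because $M$ has trace zero.

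\smallskip
\emph{Step 3. Proof of \textup{(b)} and \textup{(c)}.}
Let $t$ be admissible. Let $\psi$ be $\psi_m^{\theta^0+t}$ or $\psi_{k-m}^{\theta^0+t}$, with eigenvalue $E=E(\phi\pm t)$. Apply $\Pi$ to the eigenvalue equation. Using $L_{\theta^0+t}=L_{\theta^0}+tL'_{\theta^0}+O(t^2)$ and Step 1, we get
$$(M+tD)\Pi\psi=(E-\bar E)\Pi\psi+O(|t|e^{-cK}).$$
The eigenvalues of $M+tD$ are $\pm\omega(t)$, and $\omega(t)\ge K^{-C}|t|$. Thus the error is exponentially small \emph{relative to} $\omega(t)$. It follows that $|E-\bar E|/\omega(t)\approx1$ and that $\psi$ is exponentially close to the corresponding eigenvector of $M+tD$.

By monotonicity, $E(\phi\pm t)-\bar E$ has the sign $\pm\varsigma\sgn t$. Moreover, for some $b$ with $|b|=1$,
$$\varsigma\sgn t\,(M+tD)=\omega(t)\begin{pmatrix}\cos2\vartheta&\bar b\sin2\vartheta\\ b\sin2\vartheta&-\cos2\vartheta\end{pmatrix}.$$
This proves (b), and it proves (c) for admissible $t$. For general $t$, Lemma \ref{window}(ii) gives admissible $t_-<t<t_+$ with $|t_\pm-t|\le t^2$. Then $E$ lies between $E(\phi+t_-)$ and $E(\phi+t_+)$, and $\omega(t_\pm)/\omega(t)\approx1$.

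\smallskip
\emph{Step 4. Proof of \textup{(d)}.}
Choose an admissible $t$ within a factor $2$ of $e^{-2\pi h''|k-2m|}$. In both cases of \eqref{alt}, \eqref{two} shows that the norm of $\psi_m^{\theta^0+t}$ on $\{|n-m|>K/10\}$ tends to $0$ as $K\to\infty$. By (a), $\la J\mathbf e,\psi_m^{\theta^0+t}\ra\to0$. By (b), $\vartheta(t)\to0$, and so $g=o(|t|)$.
\end{proof}

Every gap $G_\ell$ with $|\ell|$ large arises in this way, with $k=-\ell$, $m=0$ and $\theta^0=\rho(G_\ell)$. Since $h''$ and $h'$ can be taken arbitrarily close to $h$, part (d) proves $\gamma_-\ge2\pi h$.

\section{The spectral type at every phase}\label{sec5}
When $\theta$ has infinitely many $\e$-resonances we use the following notation. Let $K_j=|k_j|$ and $p_j(m)=p(k_j,m)$, and let $t_j\in(-\frac14,\frac14]$ satisfy $2t_j=2\theta+k_j\cdot\alpha\bmod1$. Since $\kappa(2K_{j+1})^{-\tau}\le2|t_j|+2|t_{j+1}|$, for large $j$ we have
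\begin{equation}\label{sparse}
cK_{j+1}^{-\tau}\le|t_j|\le\tfrac12e^{-\e K_j},\qquad K_{j+1}\ge e^{cK_j},\qquad\sum_{i>j}|t_i|\le\frac{|t_j|}{10}.
\end{equation}
We apply Section \ref{sec4} with $k=k_j$ and $\theta^0=\theta-t_j$, and we write $\mathcal W_j(m)$ for the window. It contains $E_m=E(\phi+t_j)$ and $E_{k_j-m}=E(\phi-t_j)$, which lie on opposite sides of $G$. If it meets $I_1$, then \eqref{p} and Proposition \ref{rot}(c) give
\begin{equation}\label{ptheta}
2\sqrt{p_j(m)(1-p_j(m))}=\frac{g}{|E_m-E_{k_j-m}|}=\big(1+O(e^{-cK_j})\big)\sin2\vartheta(t_j).
\end{equation}

\subsection{The reflection chain}

\begin{Lemma}\label{chain}
The limit $E_\infty$ exists, and $\nu_\theta$ has the properties stated in the last two sentences of Theorem \ref{main}\textup{(2)}. Its atoms are the $E_m$ with $\sum_jp_j(m)<\infty$.
\end{Lemma}

\begin{proof}
Fix $X_0$. For large $j$ we have $|X_{j-1}|\le2K_{j-1}\le K_j/10$. A jump at time $i$ changes $\rho(E_{X_{i-1}})$ by at most $2|t_i|$. So \eqref{sparse} gives, for all $i\ge j-1$,
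\begin{equation}\label{stay}
\big|\rho(E_{X_i})-\dz{\theta-t_j+X_{j-1}\cdot\alpha}\big|\le e^{-\e K_j},\qquad\text{and hence}\quad E_{X_i}\in\mathcal W_j(X_{j-1}).
\end{equation}
By Lemma \ref{window}(i) the limit exists. By Proposition \ref{rot}(c) and (d), its possible values in $I$ are covered by $2^j$ intervals of length $e^{-cK_j}$. They therefore form a set of Hausdorff dimension zero.

Suppose two paths first differ at a large time $j$. Their values of $\rho(E_{X_j})$ differ by $2|t_j|$, and afterwards each moves by at most $|t_j|/5$. So their limits differ. Thus each energy is the limit of only finitely many paths from $X_0$. A single path with infinitely many jumps has probability zero, since $p_j\le\frac12$. There are only countably many other paths. Finally, the chain is eventually constant at $m$ with positive probability if and only if $\prod_j(1-p_j(m))>0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
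By Lemma \ref{approx}, for large $j$ we can choose
$$\theta_j\in\mathcal D(K_j),\qquad|\theta_j-\theta|\le\tfrac14e^{-\sigma K_{j+1}/8}.$$
Write $\psi_m^j=\psi_m^{\theta_j}$. At the resonance $k_j$, the number $\theta_j-\theta^0=t_j(1+O(e^{-K_j}))$ is admissible. The number $\theta_{j-1}-\theta^0$ is mild, because $k_j$ is not a $\frac\sigma4$-resonance of $\theta_{j-1}$. In particular $E_m(\theta_{j-1})\in\mathcal W_j(m)$. Now combine Proposition \ref{rot}(a) and (b) with \eqref{ptheta}. For $|m|\le K_j/10$ and $E_m\in I_1$ we obtain
\begin{equation}\label{step}
\psi_m^{j-1}=b_1\sqrt{1-p_j(m)}\,\psi_m^j+b_2\sqrt{p_j(m)}\,\psi_{k_j-m}^j+O(e^{-cK_j}),\qquad|b_1|=|b_2|=1 .
\end{equation}

Let $\mathcal M_i=\{m:|m|\le30K_i,\ E_m\in I_{1/2}\}$. For $m\in\mathcal M_i$, let $\mu_{i,m}$ be the spectral measure of $\psi_m^i$ with respect to $L_\theta$. For any $m$, let $\nu_{i,m}$ be the law of $E_\infty$ given $X_i=m$. The event $X_i=m$ has positive probability, so $\nu_{i,m}\ll\nu_\theta$.

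\begin{Lemma}\label{three}
For large $i$ the following statements hold.
\begin{enumerate}
\item For $m\in\mathcal M_i$, $\|\mu_{i,m}-\nu_{i,m}\|\le e^{-cK_{i+1}}$ in total variation.
\item For each $f\in\Ran\chi_I(L_\theta)$, the distance from $f$ to the span of $\{\psi_m^i\}_{m\in\mathcal M_i}$ tends to $0$ as $i\to\infty$.
\item If $m\in\mathcal M_i$, $|n|\le30K_i$ and $n\ne m$, then $|E_m(\theta_i)-E_n(\theta_i)|\ge K_{i+1}^{-C}$.
\end{enumerate}
\end{Lemma}

We deduce the theorem from this lemma first. Let $B\subset I$ be a Borel set.

Suppose $\nu_\theta(B)=0$. By (1), $\|\chi_B(L_\theta)\psi_m^i\|^2\le e^{-cK_{i+1}}$ for $m\in\mathcal M_i$. Since $\#\mathcal M_i\le CK_i^d$, (2) gives $\chi_B(L_\theta)=0$.

Conversely, suppose $\chi_B(L_\theta)=0$, and fix $X_0$. For large $i$ we have $|X_i|\le2K_i$. If $X_i\in\mathcal M_i$, then $\nu_{i,X_i}(B)\le e^{-cK_{i+1}}$ by (1). If not, then $\mathcal W_{i+1}(X_i)$ misses $I$, and $\nu_{i,X_i}(B)=0$. Averaging over $X_i$ and letting $i\to\infty$ gives $\nu_\theta(B)=0$. So $\nu_\theta|_I$ is the maximal spectral type of $L_\theta$ in $I$.

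It remains to show that the spectrum in $I$ is simple. We use cyclic approximation in the spirit of \cite{KS}. We have $\|(L_\theta-E_m(\theta_i))\psi^i_m\|\le Ce^{-\sigma K_{i+1}/8}$. By (3) there are disjoint intervals $\Delta_m$ such that $\Psi_i=\sum_{m\in\mathcal M_i}\psi_m^i$ satisfies
$$\chi_{\Delta_m}(L_\theta)\Psi_i=\psi_m^i+O(e^{-cK_{i+1}}).$$
Let $\mathsf P_i$ be the projection onto the cyclic subspace of $\Psi_i$. By (2), $\mathsf P_if\to f$ for every $f\in\Ran\chi_I(L_\theta)$. If the spectrum in $I$ were not simple, this space would contain unit vectors $f_1,f_2$ that are orthogonal and of equal norm in each fiber of the spectral representation. But $\mathsf P_i$ has rank at most one in each fiber, so $\|\mathsf P_if_1\|^2+\|\mathsf P_if_2\|^2\le1$. This is a contradiction, and the theorem follows.\qed

\begin{proof}[Proof of Lemma \ref{three}]
(1) Every label $X_j$ that can be reached from $X_i=m$ has $|X_j|\le K_{j+1}/10$. It also has $E_{X_j}\in\mathcal W_{i+1}(m)\subset I_1$, as in \eqref{stay}. So we may iterate \eqref{step}. At time $j$, the paths that jump end in $\{|n|\ge9K_j/10\}$ and the others end in $\{|n|\le K_j/10\}$. By induction, distinct paths from $m$ have distinct endpoints. Therefore, for $j>i$,
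$$
\Big\|\psi_m^i-\sum_na_n\psi_n^j\Big\|\le C\sum_{l>i}2^{l-i}e^{-cK_l},\qquad|a_n|^2=\mathbb P(X_j=n\mid X_i=m).
$$
Thus the spectral measure of $\psi_m^i$ for $L_{\theta_j}$ is within $e^{-cK_{i+1}}$, in total variation, of the conditional law of $E_{X_j}(\theta_j)$. Let $j\to\infty$. The first measure converges weakly to $\mu_{i,m}$. The second converges weakly to $\nu_{i,m}$, because $E_{X_j}(\theta_j)$ and $E_\infty$ both lie in $\mathcal W_{j+1}(X_j)$. The total variation norm is weakly lower semicontinuous, so (1) follows.

(2) Take a continuous $F:\R\to[0,1]$ that equals $1$ on $I$ and $0$ off $I_{1/4}$. Then $f=F(L_\theta)f$ is approximated by $F(L_{\theta_i})f'$, with $f'$ finitely supported and $i$ large. Expand the latter vector in the $\psi_m^i$. By \eqref{tail}, the terms with $|m|>30K_i$ contribute $o(1)$. The other nonzero terms have $m\in\mathcal M_i$, since $E_m$ and $E_m(\theta_i)$ both lie in $\mathcal W_{i+1}(m)$.

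(3) We have $\dz{(m-n)\cdot\alpha}\ge cK_i^{-\tau}$ and
$$\dz{2\theta_i+(m+n)\cdot\alpha}\ge\dz{(m+n-k_{i+1})\cdot\alpha}-2e^{-\e K_{i+1}}\ge cK_{i+1}^{-\tau}.$$
Now use \eqref{diff}, \eqref{sep} and \eqref{sparse}.
\end{proof}

\subsection{Proof of Theorem \ref{eig}}\label{pfeig}
By Proposition \ref{finite}, Theorem \ref{main} and Lemma \ref{chain}, every eigenvalue in $I$ is one of the $E_m$. Conversely, every $E\in\Sigma$ with $\rho(E)=\dz{\theta+m\cdot\alpha}$ is one of them. Indeed, either $E=E_m$, or $2\theta+k\cdot\alpha\in\Z$ for some $k$ and $E=E_{k-m}$. So fix $E=E_m\in I$, and write $\rho(E)=\pm(\theta+m\cdot\alpha)\bmod1$. Then
$$\eta_\ell:=\dz{2\rho(E)-\ell\cdot\alpha}=\dz{2\theta+(2m\mp\ell)\cdot\alpha}.$$

The gaps that miss $I$ stay away from $E$ and have finite total length, so they do not affect \eqref{series}. Suppose next that $G_\ell$ meets $I$, that $|\ell|$ is large, and that $2m\mp\ell$ is not an $\e$-resonance. Then $2|\rho(E)-\rho(G_\ell)|\ge\eta_\ell\ge e^{-\e|\ell|-2\e|m|}$. Proposition \ref{rot}(c), applied to $G_\ell$, and the monotonicity of $\rho$ give $|E-c_\ell|\ge e^{-2\e|\ell|}$. Part (d) gives $|G_\ell|\le e^{-h|\ell|}$. As $\e\le h/80$, these gaps affect neither \eqref{series} nor \eqref{expcond}. If $\theta$ has finitely many $\e$-resonances, both conditions therefore hold, and Proposition \ref{finite} finishes the proof.

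Now let $\theta$ have infinitely many $\e$-resonances, and let $2m\mp\ell=k_j$ with $j$ large. Then $G_\ell$ is the gap $G\subset\mathcal W_j(m)\subset I$ of Section \ref{sec4}. By Proposition \ref{rot}(c) and \eqref{ptheta},
$$
\frac{|G_\ell|^2}{|E-c_\ell|^2}\asymp\sin^22\vartheta(t_j)\asymp p_j(m),\qquad\frac{|G_\ell|}{\eta_\ell}=s\tan2\vartheta(t_j).
$$
So \eqref{series} is equivalent to $\sum_jp_j(m)<\infty$. By Lemma \ref{chain} this proves the first assertion. Since $K_j^{-C}\le s\le4\pi$, condition \eqref{expcond} is equivalent to
\begin{equation}\label{pexp}
p_j(m)\le e^{-cK_j}\quad\text{for some $c>0$ and all large $j$.}
\end{equation}

Assume \eqref{pexp}. By \eqref{step} we can arrange that $\|\psi_m^j-\psi_m^{j-1}\|\le e^{-cK_j}$. The limit $\psi$ is an eigenfunction for the simple eigenvalue $E$. For $2K_j\le|n|<2K_{j+1}$, \eqref{tail} gives
$$|\psi(n)|\le|\psi_m^j(n)|+Ce^{-cK_{j+1}}\le Ce^{-c|n|}.$$

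Conversely, suppose the normalized eigenfunction $\psi$ decays exponentially. By Proposition \ref{rot}(c) and (d) at $k_{j+1}$, we have $|E-E_m(\theta_j)|\le e^{-cK_{j+1}}$. Hence $\|(L_{\theta_j}-E_m(\theta_j))\psi\|\le e^{-cK_{j+1}}$. Expand $\psi$ with respect to $L_{\theta_j}$, as in Step 1 of that proposition. Use \eqref{tail} for the labels $|n|>30K_j$, and Lemma \ref{three}(3) for the others. This gives $\psi=\psi_m^j+O(e^{-cK_j})$. With $\mathbf e$ and $J$ taken at the resonance $k_j$, it follows that
$$\sqrt{p_j(m)}=|\la J\mathbf e,\psi\ra|+O(e^{-cK_j}).$$
The vector $J\mathbf e$ is concentrated at $k_j-m$ up to an exponentially small error, so \eqref{pexp} holds.\qed

\subsection{Proof of Corollary \ref{cor}}
We already know that $\gamma_-\ge2\pi h>\e$. Let $\delta(\theta)<\gamma_-$. We may assume that $\theta$ has infinitely many $\e$-resonances. For large $j$, consider any $|m|\le2K_{j-1}=o(K_j)$ whose gap $G$ meets $I$. Then $g/|t_j|\le e^{-cK_j}$, so $p_j(m)\le e^{-cK_j}$ by \eqref{ptheta}. By the Borel--Cantelli lemma, almost every path makes only finitely many jumps across gaps that meet $I$. If $E_\infty\in I$, all late jumps are of this kind, by \eqref{stay} and Lemma \ref{window}(i). So the spectrum in $I$ is pure point, and \eqref{pexp} gives exponential decay.

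Let $\delta(\theta)>\gamma_+$. Then there are infinitely many $\e$-resonances. For each $E_m\in I$ we have $g(k_j,m)/|t_j|\to\infty$ along a subsequence, and there $p_j(m)\to\frac12$. So $\nu_\theta|_I$ has no atoms.\qed

\section{Reducibility without completeness}
In this section we prove Theorem \ref{example} by successive small perturbations. The effect of a perturbation on the gaps is governed by squares of eigenfunctions, which we must keep linearly independent.

Apply Proposition \ref{kam} to $V=0$ on $[-2,2]$, with $h=1$ and $h'=\frac12$. We get a ball $\mathcal V=\{\|V\|_1<\epsilon_*\}$ on which $\Sigma=\AR$ and Lemma \ref{bloch} holds uniformly. So Sections \ref{sec3}--\ref{sec5} hold on $\mathcal V$ with $I=\R$, $\sigma=\frac1{10}$ and $\e=\sigma/8$, and the constants in \eqref{tail} and Proposition \ref{rot} are uniform. For $\theta\in\Theta$, let $f_m$ be the function with Fourier coefficients $\psi_m^\theta$, and let $s_m=|\la\psi_m^\theta,L'_\theta\psi_m^\theta\ra|>0$.

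A \emph{state} is a triple $(V,\theta,S)$ with the following properties.
\begin{enumerate}
\item[(S1)] $V\in\mathcal V$ is a trigonometric polynomial, and for some $h>1$ every energy in its spectrum is $h$-almost reducible.
\item[(S2)] $\theta\in\Theta$, and $\dz{2\theta+k\cdot\alpha}\ne e^{-\e|k|}$ for all $k$.
\item[(S3)] $S\subset\Z^d$ is finite, and the functions $f_m^2$, $m\in S$, are linearly independent.
\end{enumerate}
For small $\lambda$ and almost every $\theta$, the triple $(\lambda V_0,\theta,\emptyset)$ is a state. Here (S1) follows from Proposition \ref{kam} at $V=0$, with $h=3$ and $h'=2$.

\subsection{Prescribing the gaps at a new resonance}
Fix a state and a finite set $T\supset S$. There is a sequence of pairs $(k,\theta^0)$ with
$$K=|k|\to\infty,\qquad2\theta^0+k\cdot\alpha\in\Z,\qquad|\theta^0-\theta|\le C/K.$$
Indeed, if $q$ is a continued fraction denominator of $\alpha_1$, then the points $n\alpha_1$ with $q\le n<2q$ are $\frac2q$-dense in $\T$. All limits below are taken along this sequence.

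Let $|t|\le e^{-\e K}$. For $|k'|\le\ln^2K$, the ratio of $\dz{2(\theta^0+t)+k'\cdot\alpha}$ to $\dz{2\theta+k'\cdot\alpha}$ tends to $1$ uniformly. For $\ln^2K<|k'|\le K$ and $k'\ne k$, the first quantity is at least $cK^{-\tau}>e^{-\e|k'|}$. Combine this with Lemma \ref{window}(ii). For any $0<t_1\le\frac14e^{-\e K}$ we find $t=t_1(1+o(1))$ such that $\theta^0+t$ satisfies (S2) and its $\e$-resonances are exactly $k$ and those of $\theta$. We call such $t$ \emph{clean}.

Take a clean $t_*\sim e^{-\sigma K/5}$, and put $\varphi_m=\psi_m^{\theta^0+t_*}$ for $m\in T$. The number $t_*$ is mild, and $\theta^0+t_*\in\mathcal D(K_0)$ with $K_0$ independent of $k$. So $|\varphi_m(n)|\le Ce^{-\sigma|n|}$ by \eqref{tail}. Since $E_m(\theta)$ is simple, we may assume $\varphi_m\to\psi_m^\theta$ in $\ell^1$.

Fix $1<h_2<h_1<h$ and put $\xi=e^{-2\pi h_1K}$. We denote by $\mathbf e_m,\zeta_m$ the data of Proposition \ref{rot} for $V$. A tilde marks objects attached to a perturbed potential $\tilde V$.

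\begin{Lemma}\label{prescribe}
Let $K$ be large and let $z_m\in\C$, $|z_m|\le\xi$, for $m\in S$. Then there is $\tilde V$ satisfying \textup{(S1)}, with $\|\tilde V-V\|_1=o(1)$, such that $\tilde\zeta_m=z_m$ for $m\in S$. Moreover, for $m\in T$,
$$\tilde\zeta_m=O(\xi),\qquad\tilde{\mathbf e}_m\approx\varphi_m,\qquad\tilde s_m\to s_m .$$
\end{Lemma}

\begin{proof}
By (S3) there are trigonometric polynomials $w_m$ with $\int w_mf_n^2=\delta_{mn}$ for $m,n\in S$. For $y\in\C^S$ with $|y_m|\le2$, put
$$w=\sum_{m\in S}y_mw_m,\qquad W=2\xi\operatorname{Re}(e^{2\pi ik\cdot x}w),\qquad\tilde V=V+W .$$
Then $\|W\|_{h_2}\to0$, so $\tilde V$ satisfies (S1) by Proposition \ref{kam} and compactness.

Fix $m\in T$, and drop it from the notation for $\mathbf e$, $\zeta$ and $\varphi$. Since $\|W\|_\infty=O(\xi)$, the vector $\varphi$ satisfies the hypotheses of Step 1 of Proposition \ref{rot} for $\tilde L_{\theta^0}$, with $E=\tilde E_m(\theta^0+t_*)$. It also satisfies \eqref{onecenter}. So Step 2 gives $\tilde{\mathbf e}\approx\varphi\approx\mathbf e$ and $\tilde s_m\to s_m$. Here we fix the unimodular factors by $\la\varphi,\tilde{\mathbf e}\ra>0$ and $\la\varphi,\mathbf e\ra>0$.

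By \eqref{MD},
$$
\la J\tilde{\mathbf e},(\tilde L_{\theta^0}-L_{\theta^0})\mathbf e\ra=\tilde\zeta\la\tilde{\mathbf e},\mathbf e\ra-\zeta\la J\tilde{\mathbf e},J\mathbf e\ra+\Delta\la J\tilde{\mathbf e},\mathbf e\ra,
$$
where $\Delta=O(\xi)$ is the displacement of the midpoint of the gap. We have $\zeta=o(\xi)$, because $\gamma_-\ge2\pi h$ for $V$. The left side equals $\int e^{-2\pi ik\cdot x}Wf_m^2+o(\xi)$. Hence, uniformly in $y$,
$$\tilde\zeta_m/\xi=\int_{\T^d} wf_m^2+o(1),$$
and for $m\in S$ the right side is $y_m+o(1)$.

For fixed $k$, the projection $\tilde\Pi$ depends continuously on $y$. Indeed, its range is spanned by two orthonormal eigenfunctions that obey \eqref{tail} uniformly. Their eigenvalues, the endpoints of the gap, are continuous in $y$. So any limit of such pairs spans the range of the limiting $\tilde\Pi$. It follows that $\tilde{\mathbf e}_m$ and $\tilde\zeta_m$ are continuous in $y$. Brouwer's theorem, applied to $y\mapsto y+(z-\tilde\zeta)/\xi$ on the polydisc $\{|y_m|\le2\}$, completes the proof.
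\end{proof}

\subsection{Two moves}
Given $z$ and a clean $t$, we pass to $(\tilde V,\theta^0+t)$. Let $F_n$ denote the functions $f_n$ for this new pair. For $m\in T$, let $\Phi_m$ be the function with Fourier coefficients $\varphi_m$, so that $\Phi_m\to f_m$. Define $\vartheta_m\in[0,\frac\pi4)$ by $\tan2\vartheta_m=|\tilde\zeta_m|/(\tilde s_mt)$. By Proposition \ref{rot}(b), up to errors $O(e^{-c_0K})$ in $L^2$,
\begin{align*}
F_m&=\cos\vartheta_m\,\Phi_m+b_m\sin\vartheta_m\,e^{2\pi ik\cdot x}\bar\Phi_m,\\
F_{k-m}&=-\bar b_m\sin\vartheta_m\,\Phi_m+\cos\vartheta_m\,e^{2\pi ik\cdot x}\bar\Phi_m .
\end{align*}
The exponent $c_0\in(0,\sigma/2)$ can be taken independent of the state, since the estimates of Section \ref{sec4} are uniform on $\mathcal V$ and $\xi\le e^{-2\pi K}$.

We use the following consequence of the decay of $\varphi_m$. Suppose $F=a\Phi_m+a'e^{2\pi ik\cdot x}\bar\Phi_m+O(e^{-c_0K})$ in $L^2$, with $a,a'$ bounded, and fix $n$. Up to $O(e^{-c_0K})$, the Fourier coefficient of $F^2$ at $n$ is that of $a^2\Phi_m^2$ at $n$, and its coefficient at $2k+n$ is that of $a'^2\bar\Phi_m^2$ at $n$.

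\smallskip
\emph{Move A: adding a label $m_*\notin S$.} Let $T=S\cup\{m_*\}$. If (S3) holds for $T$, we simply replace $S$ by $T$. Otherwise the linear relations among $\{f_m^2\}_{m\in T}$ form a line. Orthonormal analytic functions cannot have proportional squares. So there are distinct $m_1,m_2\in S$ at which every nontrivial relation has nonzero coefficients.

Choose $z_{m_1}=\xi$, choose $z_m=0$ for the other $m\in S$, and take a clean $t\sim\xi e^{c_0K/4}$. Along a subsequence, $e^{c_0K/4}\vartheta_m\to\beta_m<\infty$ for all $m\in T$, with $\beta_{m_1}>0=\beta_{m_2}$. We claim that $(\tilde V,\theta^0+t,T)$ is a state for large $K$.

If not, take relations $\sum_Ta_mF_m^2=0$ with $\max|a_m|=1$, and pass to limits of $a_m$ and $b_m$. The coefficients at fixed $n$ give $\sum a_mf_m^2=0$, so $a_{m_1}\ne0$. The coefficients at $2k+n$, multiplied by $e^{c_0K/2}$, give $\sum a_mb_m^2\beta_m^2\bar f_m^2=0$. The complex conjugate is a relation that involves $m_1$ but not $m_2$, which is impossible.

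By \eqref{ptheta}, the new state has $p(k,m)<e^{-c_0K/4}$ for all $m\in T$.

\smallskip
\emph{Move B: splitting a set $A\subset S$ of active labels.} Let $T=S$. Choose $z_m=s_me^{-K^2}$ for $m\in A$, choose $z_m=0$ for $m\in S\setminus A$, and take a clean $t\sim e^{-K^2}$. Then $\vartheta_m\to\pi/8$ on $A$, and $\vartheta_m=0$ on $S\setminus A$. We claim that $(\tilde V,\theta^0+t,S\cup(k-A))$ is a state for large $K$.

If not, take normalized relations $\sum_S(a_mF_m^2+a'_mF_{k-m}^2)=0$ and pass to limits. The coefficients at $n$ and at $2k+n$, together with (S3), give
$$a_m\cos^2\vartheta_m+a_m'\bar b_m^2\sin^2\vartheta_m=0,\qquad a_mb_m^2\sin^2\vartheta_m+a'_m\cos^2\vartheta_m=0 .$$
The determinant is $\cos2\vartheta_m\ne0$. So all the coefficients vanish, a contradiction.

By \eqref{ptheta}, the new state has $p(k,m)>\frac1{10}$ on $A$, and $p(k,m)=0<e^{-c_0K/4}$ on $S\setminus A$. The labels in $k-A$ are new.

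\subsection{Proof of Theorem \ref{example}}
Enumerate $\Z^d$, and start from a state $(\lambda V_0,\theta,\emptyset)$. In round $r=1,2,\dots$ we first add the $r$-th point of $\Z^d$ to $S$ by Move A, unless it is already there. We then perform Move B. Its active labels are those that entered $S$ in a round $r'\ge r/2$. In round $r$ we require $e^{-c_0K/4}\le2^{-r-10}$.

Each move changes $(V,\theta)$ by as little as we wish, and each $p(k,m)$ is continuous in $(V,\theta)$ at the state where it is created. We can therefore arrange that the states converge to a pair $(V,\theta)$, with $V\in\mathcal V$ as close to $\lambda V_0$ as desired, and that the following properties survive in the limit:
\begin{itemize}
\item the finitely many strict inequalities for $p(k,m)$ recorded at each move;
\item each chosen $k$ is an $\e$-resonance, and $\dz{2\theta+k\cdot\alpha}<3e^{-K^2}$ in Move B.
\end{itemize}
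No other resonances appear beyond those of the initial phase, since nonresonance is a closed condition. In particular $\delta(\theta)=\infty$.

Each $m$ is eventually an inactive element of $S$, so \eqref{pexp} holds for every $m$. Assertion (1) now follows from Sections \ref{pfeig} and \ref{dual}.

Suppose that at the end of round $r$ the chain sits at a label that entered $S$ in round $r$. This label is active in rounds $r+1,\dots,2r$. With probability at least
$$q_r=1-(9/10)^r-2^{-r-10},$$
the next jump occurs at Move B of one of these rounds. It then lands on a label that enters $S$ in that round. So the chain makes infinitely many jumps with conditional probability at least $\prod_{r\ge1}q_r>0$.

Let $r(m)$ be the round in which $m$ enters $S$. Then $r(m)\to\infty$ as $|m|\to\infty$. With positive probability the chain starts at $m$, stays there through round $r(m)$, and then jumps infinitely often. On this event $\rho(E_\infty)=\dz{\theta+m\cdot\alpha}+o(1)$ as $|m|\to\infty$. So the continuous part of $\nu_\theta$ charges $\rho^{-1}(O)$ for every nonempty open $O\subset(0,\frac12)$. Every open interval that meets $\Sigma$ contains such a set. Assertion (2) now follows from Theorem \ref{main}.\qed

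\section{Appendix: proof of Proposition \ref{kam}}
We run Eliasson's scheme \cite{E} in the quantitative form developed in \cite{HY,LYZZ}. Weak resonances are undone at the end, as in \cite{GYZ2}. The basic step is the following lemma, which goes back to Hou and You \cite{HY}.

\begin{Lemma}\label{hy}
Let $A\in SL(2,\R)$ with $\|A\|\le2$. Let $\mathcal LY=A^{-1}Y(\cdot+\alpha)A-Y$ act on the $sl(2,\R)$-valued functions on $\T^d$ with norm $\|\cdot\|_h$. Let $\mathsf P$ be a projection of this space that keeps a given set of Fourier coefficients of $Y^+$ and $Y^-$. Suppose $\mathcal L$ is invertible on $\Ran\mathsf P$, with inverse of norm at most $\mu^{-1}$, where $\mu\le1$. If $\|f\|_h\le c\mu^2$, then there are $Y$ and $f'$ with
$$e^{-Y(\cdot+\alpha)}Ae^fe^Y=Ae^{f'},\qquad\mathsf Pf'=0,\qquad\|Y\|_h\le2\|f\|_h/\mu,\qquad\|f'\|_h\le2\|f\|_h .$$
\end{Lemma}

\begin{proof}
Write $\log(e^{-A^{-1}Y(\cdot+\alpha)A}e^fe^Y)=f-\mathcal LY+N(f,Y)$, where $N$ is analytic and vanishes to second order. The map $Y\mapsto\mathcal L^{-1}\mathsf P(f+N(f,Y))$ is a contraction of the ball of radius $2\|f\|_h/\mu$ in $\Ran\mathsf P$, on which $\|N\|_h\le\|f\|_h$. At its fixed point, $f'=(1-\mathsf P)(f+N)$.
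\end{proof}

\emph{The iteration.} Let $\epsilon_0$ be small, depending only on $\alpha,h,h'$. Put
$$h_\infty=\tfrac12(h+h'),\quad h_j=h_\infty+2^{-j}(h-h_\infty),\quad\epsilon_j=\epsilon_0^{2^j},\quad N_j=|\ln\epsilon_j|^2 .$$
Then $e^{-2\pi(h_j-h_{j+1})N_j}\le\epsilon_j^5$.

Since $E_*\in\Sigma$, the limiting constant in the definition of almost reducibility is not hyperbolic. So it has conjugates arbitrarily close to a rotation. Hence there is a conjugacy $\Phi$, of some degree $\ell_0$, that transforms $S_E^{V'}$ into $A_0e^{f_0}$ for all $(E,V')$ near $(E_*,V)$, where $A_0$ is a rotation and $\|f_0\|_h\le\epsilon_0$.

Suppose we have reached $A_je^{f_j}$ with $\|A_j\|\le2$ and $d_j:=\|f_j\|_{h_j}\le\epsilon_j$. Let $\lambda_j^{\pm1}$ be the eigenvalues of $A_j$. We write $[F]$ for the mean value of $F$.

\smallskip
\emph{Nonresonant step.} Suppose $|e^{2\pi ik\cdot\alpha}\lambda_j^{\pm2}-1|\ge\epsilon_j^{1/10}$ for all $0<|k|\le N_j$. By Cramer's rule, Lemma \ref{hy} applies to these modes with $\mu=c\epsilon_j^{3/10}$. We get a conjugacy $e^{Y_j}$, and with $A_{j+1}=A_je^{[f']}$,
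$$\|Y_j\|_{h_j}\le d_j^{2/3},\qquad\|A_{j+1}-A_j\|\le Cd_j,\qquad d_{j+1}\le\epsilon_jd_j .$$

\emph{Resonant step.} Otherwise the Diophantine condition forces $A_j$ to be elliptic. Write $A_j=PR_\xi P^{-1}$ with $P$ as in \eqref{P}. There is $n$ with $0<|n|\le N_j$ and $\dz{2\xi-n\cdot\alpha}\le\epsilon_j^{1/10}$. Thus $\dz{2\xi}\ge\frac\kappa2|n|^{-\tau}$ and $\|P\|^2\le C|n|^\tau$.

Conjugate by $P$. Then use Lemma \ref{hy}, with $\mu=cN_j^{-2\tau}$, to remove the modes $0<|k|\le N_j^2$ of $f^+$ and the modes $0<|k-n|\le N_j^2$ of $f^-$. Finally conjugate by $Q_n$. The result is $R_{\xi-n\cdot\alpha/2}e^F$, where $F$ has no modes with $0<|k|\le N_j^2$, and
$$\|F\|_{h_j}\le CN_j^\tau e^{2\pi hN_j}d_j,\qquad\|[F]\|\le\epsilon_j^{1/2},\qquad|[F]^-|\le\epsilon_j^{1/2}e^{-2\pi h_\infty|n|}.$$
Put $A_{j+1}=R_{\xi-n\cdot\alpha/2}e^{[F]}$. The conjugacy of this step can be written as $e^{Y_j}PQ_n$, and
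\begin{gather*}
\|Y_j\|_{h_j}\le d_j^{2/3},\qquad d_{j+1}\le\epsilon_j^{3N_j}d_j,\\
A_{j+1}=\pm\Id+O(\epsilon_j^{1/10}),\qquad|A_{j+1}^-|\le2\epsilon_j^{1/2}e^{-2\pi h_\infty|n|}.
\end{gather*}

In both cases $A_{j+1}$ stays close to a rotation, so the induction continues. A subsequence of the $A_j$ converges, which proves $h'$-almost reducibility.

\smallskip
\emph{The resonances.} Let $j_1<j_2<\cdots$ be the resonant steps and $n_1,n_2,\dots$ their vectors. Put $\ell_i=\ell_0+n_1+\dots+n_i$ and $\eta_i=\dz{2\rho-\ell_i\cdot\alpha}$. For $i\ge0$ let $A^{(i)}=A_{j_{i+1}}$, or $A^{(i)}=\lim A_j$ if there is no further resonant step. For $i\ge1$ the estimates above give
$$A^{(i)}=\pm\Id+O(\epsilon_{j_i}^{1/10}),\qquad|(A^{(i)})^-|\le e^{-2\pi h_\infty|n_i|}.$$
The first relation implies $|n_{i+1}|^{-\tau}\le C\epsilon_{j_i}^{1/10}$, while $|n_i|\le|\ln\epsilon_{j_i}|^2$. From now on $C$ may depend on $\Phi$. We obtain
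\begin{equation}\label{growth}
|n_{i+1}|\ge2|n_i|\quad(i\ge1),\qquad|\ell_i|\le C+C\ln^2|n_{i+1}|\quad(i\ge0).
\end{equation}
For $j_i<j\le j_{i+1}$ the rotation number of $A_je^{f_j}$ is $\rho-\ell_i\cdot\alpha/2$, where $j_0=-1$. So $\eta_i\le C\epsilon_{j_i}^{1/20}$ for $i\ge1$ by \eqref{holder}, whereas $|\ell_i|\le C|\ln\epsilon_{j_i}|^2$. If $\rho\in\Theta$, there are therefore only finitely many resonant steps, say $q$. We put $j_{q+1}=\infty$.

All the $A^{(i)}$, $0\le i\le q$, are then elliptic. Write $A^{(i)}=P_iR_{\xi_i}P_i^{-1}$, with $P_i$ of the form \eqref{P} and parameter $r_i$. We have $\dz{2\xi_q}=\eta_q$. For $i<q$, \eqref{holder} gives $\eta_i\le\dz{2\xi_i}+C\epsilon_{j_{i+1}}^{1/2}\le2\dz{2\xi_i}$. Let $Z_i$ be the ordered product of the $e^{Y_j}$ over $j_i<j\le j_{i+1}$. By \eqref{Pest} and \eqref{growth},
\begin{equation}\label{ri}
\sinh2r_i\le Ce^{-2\pi h'|\ell_i|}/\eta_i,\qquad\|Z_i-\Id\|_{h'}\le Ce^{-2\pi h'|\ell_i|}.
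\end{equation}

\emph{The conjugacy.} Write $X_i^\sharp=Q_{\ell_i}X_iQ_{-\ell_i}$ for $X=Z,P$. The map
$$B=\Phi Z_0P_0Q_{n_1}Z_1P_1\cdots Q_{n_q}Z_qP_qQ_{-\ell_q}=\Phi Q_{-\ell_0}\,Z_0^\sharp P_0^\sharp\cdots Z_q^\sharp P_q^\sharp$$
has degree zero and conjugates $S_E^{V'}$ to a constant rotation, which must be $R_\rho$. Call $i$ \emph{strong} if $\eta_i\le e^{-\sigma|\ell_i|}$. By \eqref{ri} and the choice of $\sigma$, we have $\|Z_i^\sharp-\Id\|_\sigma\le Ce^{-h|\ell_i|}$ for all $i$. The same bound holds for $P_i^\sharp$ if $i$ is not strong. For every $i<q$, \eqref{growth} gives
\begin{equation}\label{Psharp}
\|(P_i^\sharp)^{\pm1}\|_\sigma\le\exp(C+C\ln^2|n_{i+1}|).
\end{equation}

If no index is strong, take $\ell=0$, $P=\Id$ and $\tilde B=B$. Otherwise let $s$ be the last strong index, and take $\ell=-\ell_s$, $P=P_s$ and $\tilde B=B(P_s^\sharp)^{-1}$. By \eqref{growth} and \eqref{Psharp}, the product of the factors to the left of $P_s^\sharp$ has norm at most $\exp(C\ln^3(2+|\ell|))$. If $s<q$, the product of the factors to its right is $\Id+O(e^{-h|n_{s+1}|/2})$. By \eqref{Psharp}, this product stays bounded after conjugation by $P_s^\sharp$. Hence $\|\tilde B\|_\sigma\le Ce^{\sqrt{|\ell|}}$, and \eqref{ri} gives the remaining estimate.\qed

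\end{document}
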